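\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the measure of the spectrum of symmetric Hofstadter Hamiltonians}
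\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of Harper's operator has zero Lebesgue measure at every irrational flux. Following Wilkinson, one expects that rotation symmetry alone is responsible for this. We prove that every nontrivial finite-range one-band Hamiltonian on $\Z^2$ with a rotation symmetry of order $3$, $4$ or $6$ has Cantor spectrum of zero measure, and is purely singular continuous, for all but countably many fluxes. No smallness or genericity of the hopping is assumed. The result covers all self-dual Aubry--Andr\'e operators with an even trigonometric polynomial potential. It follows from a theorem that needs no symmetry: outside a countable set of fluxes, the critical energies of a finite-range one-band Hamiltonian have measure zero.
\end{abstract}

\maketitle

\section{Introduction}

An electron in one band of a planar crystal, placed in a uniform magnetic field, is described by the operator
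\begin{equation}\label{H}
(H_\alpha\psi)(n)=\sum_{m\in\Z^2}h(m)e^{\pi i\alpha\, m\wedge n}\psi(n-m),\qquad \psi\in\ell^2(\Z^2),
\end{equation}
where $m\wedge n=m_1n_2-m_2n_1$ and $\alpha\in\R$ is the flux through a unit cell. The hopping $h:\Z^2\to\C$ is finitely supported and satisfies $h(-m)=\overline{h(m)}$. We write $\Sigma_\alpha$ for the spectrum of $H_\alpha$.

\begin{Definition}
The hopping $h$ is symmetric if $h(m)\neq0$ for some $m\ne0$, and $h\circ M=h$ for some $M\in SL(2,\Z)$ of order $3$, $4$ or $6$.
\end{Definition}

These are the rotation symmetries of the square and triangular lattices. The simplest example is Harper's operator, where $h$ is the indicator function of the four nearest neighbors of the origin. Its spectra form the Hofstadter butterfly \cite{Hof}. They have zero measure for irrational $\alpha$, while unequal horizontal and vertical hoppings give positive measure, as predicted by Aubry and Andr\'e \cite{AA}. Wilkinson's renormalization analysis \cite{W1,W2,WA} attributes the vanishing of the measure to the symmetry, which the renormalization preserves. It leads to the following expectation.

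\medskip
\noindent{\bf Conjecture:} If $h$ is symmetric and $\alpha$ is irrational, then $\Sigma_\alpha$ is a Cantor set of zero Lebesgue measure.
\medskip

For Harper's operator this was proved by Helffer and Sj\"ostrand \cite{HS} when all partial quotients of $\alpha$ are large, by Last \cite{La} when they are unbounded, and by Avila and Krikorian \cite{AK} in the remaining case. The extended Harper model \cite{HTHK} adds next-nearest neighbors and includes the triangular lattice. Its zero measure regime is determined by the work of Avila, Jitomirskaya and Marx \cite{AJM}, and Becker, Jitomirskaya and Krasovsky \cite{BJK} recently bounded the dimension of the spectrum throughout that regime. Nearest-neighbor graphene was treated by Becker, Han and Jitomirskaya \cite{BHJ}.

Apart from the semiclassical method of \cite{HS}, which is confined to special fluxes and to symbols close to Harper's, these results rest on a reduction to a tridiagonal matrix and on explicit formulas for it. Neither is available for longer hopping. Bellissard, Guarneri and Schulz-Baldes \cite{BGS} proved transport bounds for general symmetric hopping, but we know of no result on the measure of the spectrum in this generality, even for one irrational flux.

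We prove the conjecture for every symmetric hopping, up to a countable set of fluxes.

\begin{Theorem}\label{main}
Let $h$ be symmetric. Then for all but countably many $\alpha\in\R$, the set $\Sigma_\alpha$ is a Cantor set of zero Lebesgue measure and $H_\alpha$ has purely singular continuous spectrum.
\end{Theorem}

In particular, the theorem applies to the self-dual operators of arbitrary finite range.

\begin{Corollary}\label{selfdual}
Let $V(\theta)=\sum_kV_ke^{2\pi ik\theta}$ be a nonconstant, real, even trigonometric polynomial. For all but countably many $\alpha$ and for every $\theta$, the spectrum of the operator
$$
(Lu)_n=\sum_kV_ku_{n+k}+V(\theta+n\alpha)u_n,\qquad u\in\ell^2(\Z),
$$
is a Cantor set of zero Lebesgue measure.
\end{Corollary}

\begin{Remark}
The exceptional set depends on $h$. We do not know whether it can contain an irrational number, so the conjecture remains open for these countably many fluxes. The restriction to one band is necessary. The direct sum of an anisotropic Harper operator and its rotation by $\pi/2$ is a two-band operator with fourfold symmetry, and its spectrum has positive measure at every flux.
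\end{Remark}

Theorem \ref{main} follows from a statement about arbitrary hopping. For $y\in\R^2$ let $T(z,y)$ be the operator $H_\alpha-z$ with $h(m)$ replaced by $h(m)e^{m\cdot y}$, and put
\begin{equation}\label{N}
N(z,y)=\ln\Det T(z,y),
\end{equation}
where $\Det$ is the Fuglede--Kadison determinant. For irrational $\alpha$ this is a convex, piecewise affine function of $y$ (Proposition \ref{trop}). For real $E$ it is even in $y$. Its subdifferential $\Gamma(E)$ at $y=0$ is therefore one of the following:
\begin{enumerate}
\item the point $0$, which happens exactly when $E\notin\Sigma_\alpha$;
\item a segment;
\item a polygon with nonempty interior. In this case we call $E$ {\it critical}.
\end{enumerate}
For a Schr\"odinger operator, $N$ is the maximum of $|y_1|$ and the complexified Lyapunov exponent. Case (2) then comprises the subcritical and supercritical regimes of Avila's global theory \cite{Av}, and case (3) is his critical regime.

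\begin{Theorem}\label{main2}
Assume that the support of $h$ spans $\R^2$. Then for all but countably many irrational $\alpha$, the set of critical energies of $H_\alpha$ has zero Lebesgue measure.
\end{Theorem}

For Schr\"odinger operators the conclusion holds at every irrational flux, by the work of Avila, Fayad and Krikorian \cite{AFK}. For longer hopping, Kotani theory does not by itself exclude a positive measure set of critical energies. The obstacle is that extended states running in two different lattice directions might coexist without interacting, as they do in the two-band example above. The proof of Theorem \ref{main2} rules this out in three steps.

First, a positive measure set of critical energies forces a linear relation among four Green's functions, valid on a disc of complex energies (Section \ref{sec:id}). Second, these Green's functions belong to a Gevrey class in the flux. If the relation holds for uncountably many fluxes, it therefore holds up to an error $e^{-cq^2}$ along a sequence of rational fluxes $p/q$ (Section \ref{sec:up}). Third, at flux $p/q$ the Green's function is a quotient of polynomials. We show that its numerators generate the unit ideal, with coefficients of size $e^{o(q^2)}$ (Sections \ref{sec:low} and \ref{sec:bez}). This is incompatible with so small an error (Section \ref{sec:end}).

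\section{Preliminaries}

From now on the support of $h$ spans $\R^2$. We write $\T=\R/\Z$ and $\|t\|_\T$ for the distance from $t$ to $\Z$.

\subsection{Magnetic translations and Green's functions}
Let $(w_m\psi)(n)=e^{\pi i\alpha\,m\wedge n}\psi(n-m)$. Then
\begin{equation}\label{weyl}
w_mw_n=e^{\pi i\alpha\,m\wedge n}w_{m+n},\qquad w_m^*=w_{-m}.
\end{equation}
These operators generate a von Neumann algebra $\mathcal M$ with the faithful trace $\tau(B)=\langle\delta_0,B\delta_0\rangle$. An element $B\in\mathcal M$ is determined by its Fourier coefficients $\tau(Bw_{-m})$. The product of two absolutely convergent series $\sum a(m)w_m$ and $\sum b(m)w_m$ has the coefficients
$$
(a*_\alpha b)(n)=\sum_ma(m)b(n-m)e^{\pi i\alpha\,m\wedge n}.
$$

By a {\it polynomial} we mean a finitely supported function $a:\Z^2\to\C$. For $\xi\in\C^2$ we set
$$
a[\xi]=\sum_ma(m)e^{m\cdot\xi}w_m,\qquad T(z,\xi)=h[\xi]-z.
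$$
Thus $H_\alpha=h[0]$, and $T(z,y)^*=T(\bar z,-y)$ for $y\in\R^2$.

We use two families of trace preserving automorphisms. For $k\in\R^2$, conjugation by the multiplication operator $e^{ik\cdot n}$ maps $a[\xi]$ to $a[\xi+ik]$. For $M\in SL(2,\Z)$, conjugation by $\psi\mapsto\psi\circ M^{-1}$ maps $w_m$ to $w_{Mm}$. Aubry duality is the case of a rotation by $\pi/2$.

Suppose that $a[y]$ is invertible, with $y\in\R^2$. Then $a[\xi]$ has a uniformly bounded inverse for $\Re\xi$ near $y$. The function $e^{-m\cdot\xi}\tau(a[\xi]^{-1}w_{-m})$ is holomorphic in $\xi$ and independent of $\Im\xi$, so it is a constant $g(m)$. Consequently there is $\sigma>0$ such that, for $\Re\xi$ near $y$,
\begin{equation}\label{inv}
a[\xi]^{-1}=\sum_mg(m)e^{m\cdot\xi}w_m,\qquad |g(m)|e^{m\cdot y}\le Ce^{-\sigma|m|}.
\end{equation}
For every polynomial $b$ we then have
\begin{equation}\label{pair}
\tau\big(a[\xi]^{-1}b[\xi]\big)=\sum_mg(-m)b(m),
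\end{equation}
which does not depend on $\xi$. When $a[y]=T(z,y)$ we write $g(m)=g_y(m;z,\alpha)$ and call it the Green's function at $y$. It is holomorphic in $z$. Taking adjoints gives
\begin{equation}\label{conj}
g_{-y}(m;E,\alpha)=\overline{g_y(-m;E,\alpha)},\qquad E\in\R.
\end{equation}

\subsection{The Fuglede--Kadison determinant}
For $B\in\mathcal M$ let $\ln\Det B=\tau(\ln|B|)\in[-\infty,\infty)$. For matrices over $\mathcal M$ we use the trace $\tau\otimes\Tr$. We need the following facts \cite{FK,Br}. The determinant is multiplicative, and $\Det B^*=\Det B$. The determinant of a block triangular matrix with invertible diagonal blocks is the product of their determinants. Along a smooth path of invertible elements,
\begin{equation}\label{dlog}
\frac d{dt}\ln\Det B_t=\Re\tau(B_t^{-1}\dot B_t).
\end{equation}
Finally, $\ln\Det$ is plurisubharmonic along holomorphic families. By \eqref{dlog} it is pluriharmonic along invertible ones.

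\begin{Lemma}\label{slope}
Let $a$ be a polynomial such that $a[y]$ is invertible. Then $y'\mapsto\ln\Det a[y']$ is convex on $\R^2$. It is affine near $y$, with slope
\begin{equation}\label{v}
v=\Re\sum_mg(-m)a(m)\,m.
\end{equation}
The slope does not change when finitely many coefficients of $a$ are slightly perturbed.
\end{Lemma}

\begin{proof}
The function $\ln\Det a[\xi]$ is plurisubharmonic and independent of $\Im\xi$, hence convex. Formula \eqref{v} follows from \eqref{dlog} and \eqref{pair}. The same two formulas show that the derivative with respect to a coefficient of $a$ is locally independent of $y$. So the mixed derivatives vanish.
\end{proof}

We denote by $\nu$ the density of states, that is, the spectral measure of $H_\alpha$ at $\delta_0$. Then
\begin{equation}\label{thouless}
N(z,0)=\int\ln|z-t|\,d\nu(t).
\end{equation}

\subsection{Analytic cocycles}
Let $\alpha$ be irrational and let $A:\C/\Z\to GL(n,\C)$ be holomorphic. For $s\in\R$ let $L_1(s)\ge\dots\ge L_n(s)$ be the Lyapunov exponents of the products $A(\theta+is+(j-1)\alpha)\cdots A(\theta+is)$. Put $L^k=L_1+\dots+L_k$ and $L^0=0$.

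\begin{Theorem}[Avila, Jitomirskaya and Sadel {\cite[Theorems 1.2 and 1.3]{AJS}}]\label{ajs}
Each $L^k$ is convex and piecewise affine, with locally finitely many break points. If $1\le k<n$, $L_k(s)>L_{k+1}(s)$ and $L^k$ is affine near $s$, then the cocycle $(\alpha,A(\cdot+is))$ is $k$-dominated.
\end{Theorem}

Complex vector bundles over $\T$ are trivial. So $k$-domination provides a continuous $B:\T\to GL(n,\C)$ with
\begin{equation}\label{split}
B(\theta+\alpha)^{-1}A(\theta+is)B(\theta)=\diag\big(A_+(\theta),A_-(\theta)\big),
\end{equation}
where the $k\times k$ block $A_+$ carries the $k$ largest exponents. We also recall that for a continuous cocycle over an irrational rotation, the exponential growth rate of the supremum norms of the iterates equals the top exponent \cite{Fu}.

\subsection{Rational approximations}
We need approximants whose denominators avoid finitely many resonances.

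\begin{Lemma}\label{approx}
Let $\alpha$ be irrational, let $L$ be a positive integer and let $F\subset\R\setminus\Z$ be finite. There are $C>0$ and infinitely many reduced fractions $p/q$ such that
$$
|\alpha-p/q|\le Cq^{-2},\qquad \gcd(q,L)=1,\qquad \|q\gamma\|_\T\ge (Cq)^{-1}\quad(\gamma\in F).
$$
\end{Lemma}

\begin{proof}
Enlarge $L$ to a multiple of the denominators of the rational elements of $F$. For these elements the last condition then follows from the second.

Let $p_n/q_n$ be the convergents of $\alpha$. For $a\ge1$ put $p=ap_n+p_{n-1}$ and $q=aq_n+q_{n-1}$. This fraction is reduced and $|q\alpha-p|\le(a+1)^2/q$. Since $\gcd(q_n,q_{n-1})=1$, the Chinese remainder theorem gives $1\le a_0\le L$ such that $\gcd(q,L)=1$ whenever $a\equiv a_0\pmod L$. Consider the values $a=a_0+jL$ with $0\le j\le\#F$.

Let $\gamma\in F$ be irrational. Suppose that two of these values $a\ne a'$ give $\|q\gamma\|_\T<\e/q_n$ and $\|q'\gamma\|_\T<\e/q_n$. As $pq'-p'q=\pm(a-a')$ and $|p|,|p'|\le Cq_n$, we get $\|(a-a')\gamma\|_\T\le2C\e$. Since $|a-a'|\le L\,\#F$, this is impossible for a small $\e$ independent of $n$. So each $\gamma$ excludes at most one value of $a$, and at least one value remains for every $n$.
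\end{proof}

\section{The complexified determinant}

In this section and the next, $\alpha$ is irrational. The following proposition is a two-variable form of the quantization of acceleration \cite{Av,AJS}. Formula \eqref{Nt} below is close to Deninger's formula for determinants in crossed products \cite{De}, to the Thouless formula of Haro and Puig \cite{HP}, and to the multiplicative Jensen formula of Ge, Jitomirskaya, You and Zhou \cite{GJYZ}. We prove it by evaluating the determinant at complex phases where the cocycle is dominated. Ge \cite[Section 5]{Ge} used this device for Dirichlet determinants of finite-range operators.

\begin{Proposition}\label{trop}
For every $z\in\C$, the function $N(z,\cdot)$ is finite, and it is locally the maximum of finitely many affine functions. The operator $T(z,y)$ is invertible if and only if $N(z,\cdot)$ is affine near $y$.
\end{Proposition}

\begin{proof}
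After a change of basis in $SL(2,\Z)$, we may assume that $m_1$ attains its maximum $d\ge1$ on the support of $h$ at a single point $(d,d')$. Write $w_{(0,1)}=e^{2\pi i\theta}$ and $S=w_{(1,0)}$. Then $Sf(\theta)=f(\theta+\alpha)S$, and $\tau(fS^j)$ equals $\int f$ for $j=0$ and vanishes otherwise. With $S_y=e^{y_1}S$ and $s=-y_2/2\pi$,
$$
T(z,y)=\sum_{j=-d}^dc_j(\theta+is)S_y^j.
$$
The $c_j$ are trigonometric polynomials, $c_{\pm d}$ have no complex zeros, and $|c_d(\theta+is)|=|h(d,d')|e^{d'y_2}$.

Let $A$ be the $2d\times2d$ companion matrix, which acts on $\Psi=(\Psi_{-d},\dots,\Psi_{d-1})$ by
$$
(A\Psi)_j=\Psi_{j+1}\quad(j<d-1),\qquad (A\Psi)_{d-1}=-c_d^{-1}\sum_{j<d}c_j\Psi_j.
$$
It is holomorphic and invertible on $\C/\Z$. Let $L_i(s)$ be its exponents, and define
\begin{equation}\label{Nt}
\widetilde N(y)=\ln|h(d,d')|+d'y_2-dy_1+\sum_{i=1}^{2d}\max\{L_i(s),y_1\}.
\end{equation}
The last sum equals $\max_{0\le k\le2d}\{L^k(s)+(2d-k)y_1\}$. By Theorem \ref{ajs}, $\widetilde N$ is locally the maximum of finitely many affine functions.

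Consider the matrix $\mathcal S=S_y-A(\theta+is)$ over $\mathcal M$. Take $\Psi_{-d}$ and $S_y\Psi_j-\Psi_{j+1}$, $j<d-1$, as new variables. This substitution is triangular with diagonal entries $\pm1$. It turns $\mathcal S$ into a triangular matrix with diagonal entries $1,\dots,1$ and $c_d^{-1}T(z,y)S_y^d$. Hence $\mathcal S$ is invertible if and only if $T(z,y)$ is, and in that case
\begin{equation}\label{lin}
\ln\Det\mathcal S=N(z,y)-\ln|h(d,d')|-d'y_2+dy_1.
\end{equation}

Assume that $\widetilde N$ is affine near $y$, and let $k$ attain the maximum at $y$. A convex function that touches an affine function from below at an interior point coincides with it. So $L^k$ is affine near $s$. The index $k$ is unique, because it determines the slope in $y_1$. Uniqueness means that $L_k(s)>y_1>L_{k+1}(s)$, with the conventions $L_0=\infty$ and $L_{2d+1}=-\infty$. Thus \eqref{split} holds, with one empty block if $k=0$ or $k=2d$, and
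$$
\mathcal S=B(\theta+\alpha)\diag\big(-A_+(1-A_+^{-1}S_y),\ S_y(1-S_y^{-1}A_-)\big)B(\theta)^{-1}.
$$
The operators $A_+^{-1}S_y$ and $S_y^{-1}A_-$ have spectral radii $e^{y_1-L_k(s)}<1$ and $e^{L_{k+1}(s)-y_1}<1$. Therefore $\mathcal S$ is invertible. All positive powers of these two operators have trace zero, so by \eqref{dlog} the two factors in parentheses have determinant one. The contributions of $B$ cancel, and
$$
\ln\Det\mathcal S=\int_\T\ln|\det A_+|\,d\theta+(2d-k)y_1=L^k(s)+(2d-k)y_1.
$$
Together with \eqref{lin} this gives $N(z,y)=\widetilde N(y)$.

The convex functions $N(z,\cdot)$ and $\widetilde N$ now agree on a dense open set, hence everywhere. We have shown that $T(z,y)$ is invertible wherever they are locally affine. The converse is contained in Lemma \ref{slope}.
\end{proof}

\section{An identity for the Green's functions}\label{sec:id}

\subsection{A lemma of Kotani type}
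As in Kotani theory \cite{Ko}, we exploit asymptotic equality in the Schwarz lemma. We apply it on a bidisc, with an arbitrary perturbation of $H_\alpha$ as the second variable. This gives information on all Fourier coefficients of the resolvent.

\begin{Lemma}\label{kotani}
Let $E\in\R$ be such that $\int\eta\,((E-t)^2+\eta^2)^{-1}d\nu(t)$ has a finite limit as $\eta\downarrow0$. Suppose that $N(E,\cdot)$ is affine near $y$ with slope $v$, and that $N(E,y)=N(E,0)+v\cdot y$. Then for every polynomial $b$ with $b(-m)=\overline{b(m)}$,
\begin{equation}\label{refl}
\lim_{\eta\downarrow0}\Re\tau\big((H_\alpha-E-i\eta)^{-1}b[0]\big)=\Re\sum_mg_y(-m;E,\alpha)b(m).
\end{equation}
\end{Lemma}

\begin{proof}
We may assume $\|b[0]\|\le1$. For $\zeta\in\C^2$ let
$$
a_\zeta=h-\zeta_1\frac{\delta_0+b}2-\zeta_2\frac{\delta_0-b}2,
$$
and let $\Omega=\{\lambda:|\lambda-E-ir|<r\}$. For $\zeta\in\Omega^2$ the imaginary part of $a_\zeta[0]$ is at most $-\min_j\Im\zeta_j<0$, so $a_\zeta[0]$ is invertible. By Proposition \ref{trop} and Lemma \ref{slope}, if $r$ is small then $a_\zeta[y]$ is also invertible, and the slope at $y$ is still $v$. Hence
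$$
u(\zeta)=\ln\Det a_\zeta[0]-\ln\Det a_\zeta[y]+v\cdot y
$$
is pluriharmonic on $\Omega^2$. It is nonnegative by convexity.

Put $\lambda=E+i\eta$, $U(\eta)=u(\lambda,\lambda)$ and $u_j=\frac{\partial u}{\partial\zeta_j}(\lambda,\lambda)$. A nonnegative harmonic function $f$ on the unit disc satisfies $|\partial f(0)|\le f(0)$. There are conformal maps from the unit disc onto $\Omega$ that send $0$ to $\lambda$, with derivative of modulus $2\eta-\eta^2/r$ and of any prescribed argument. Substituting two such maps for $\zeta_1$ and $\zeta_2$, we obtain
$$
|u_1|+|u_2|\le\frac{U(\eta)}{2\eta-\eta^2/r}.
$$
Moreover $U'(\eta)=-2\Im(u_1+u_2)$.

We have $U(\eta)=N(\lambda,0)-N(\lambda,y)+v\cdot y$, and $N(\cdot,y)$ is smooth near $E$. By \eqref{thouless} and the hypotheses, $U(\eta)\to0$ and $U'(\eta)$ has a finite limit as $\eta\downarrow0$. So $U(\eta)/\eta$ has the same limit. It follows that $u_1$ and $u_2$ stay bounded and that
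$$
\sum_{j=1}^2\big(|u_j|+\Im u_j\big)\le\frac{U(\eta)}{2\eta-\eta^2/r}-\frac{U'(\eta)}2\longrightarrow0.
$$
Both summands are nonnegative, and $(\Re u_j)^2=(|u_j|-\Im u_j)(|u_j|+\Im u_j)$. Thus $\Re u_j\to0$. Finally, \eqref{dlog} and \eqref{pair} give
$$
2(u_1-u_2)=\sum_mg_y(-m;\lambda,\alpha)b(m)-\tau\big((H_\alpha-\lambda)^{-1}b[0]\big),
$$
and \eqref{refl} follows.
\end{proof}

\subsection{Degenerate fluxes}
A {\it triple} $(D,y^1,y^2)$ consists of two points $y^1,y^2\in\Q^2$ and a closed disc $D\subset\C$ with center in $\Q$ and positive rational radius. There are countably many triples. Whenever $T(z,\pm y^1)$ and $T(z,\pm y^2)$ are invertible, we define the {\it defect}
\begin{equation}\label{X}
X(m;z,\alpha)=\big(g_{y^1}+g_{-y^1}-g_{y^2}-g_{-y^2}\big)(m;z,\alpha).
\end{equation}

\begin{Definition}\label{deg}
An irrational $\alpha$ is degenerate for the triple $(D,y^1,y^2)$ if
\begin{enumerate}
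\item $T(z,\pm y^1)$ and $T(z,\pm y^2)$ are invertible for all $z\in D$;
\item the slopes $v^1,v^2$ of $N(z,\cdot)$ at $y^1,y^2$ are linearly independent;
\item $X(m;z,\alpha)=0$ for all $m\in\Z^2$ and $z\in D$.
\end{enumerate}
\end{Definition}

By Lemma \ref{slope}, the slopes in (2) do not depend on $z\in D$. The slope at $-y^j$ is $-v^j$, since $N(E,\cdot)$ is even for real $E$.

\begin{Proposition}\label{todeg}
If the critical energies of $H_\alpha$ do not form a null set, then $\alpha$ is degenerate for some triple.
\end{Proposition}

\begin{proof}
By Fatou's theorem, the first hypothesis of Lemma \ref{kotani} holds for almost every $E$. So it holds for uncountably many critical energies. Let $E$ be one of them.

By Proposition \ref{trop}, $N(E,y)=N(E,0)+\max_{v\in\Gamma(E)}v\cdot y$ for small $y$. The polygon $\Gamma(E)$ has two linearly independent vertices $v^1,v^2$. Choose a small $y^j\in\Q^2$ in the open cone where the maximum is attained only at $v^j$. Then $T(E,\pm y^j)$ is invertible. So there is a disc $D\ni E$ such that the triple $(D,y^1,y^2)$ satisfies (1) and (2).

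Lemma \ref{kotani} applies to both $y^1$ and $y^2$, and the left side of \eqref{refl} does not involve $y$. By \eqref{conj}, the right side equals $\frac12\sum_m(g_y+g_{-y})(-m)b(m)$. The admissible $b$ span all polynomials over $\C$. Hence $X(m;E,\alpha)=0$ for every $m$.

Some triple is obtained in this way from infinitely many energies $E$. As $X(m;\cdot,\alpha)$ is holomorphic near $D$, condition (3) holds for that triple.
\end{proof}

\begin{Remark}
For Harper's operator, $N(E,y)=\max\{|y_1|,|y_2|\}$ on the spectrum \cite{Av}. The four Green's functions are then Neumann series supported in the half planes $\pm m_1\ge1$ and $\pm m_2\ge1$, and the defect is nonzero at $m=(1,0)$. So the argument above already gives zero measure for every irrational flux. This is in the spirit of the combination of Kotani theory and duality in \cite{GJLS,AJM}. For general $h$ the vertices of $\Gamma(E)$ may lie inside the convex hull of the support of $h$, and the Green's functions are not explicit.
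\end{Remark}

\section{Upper bound for the defect at nearby fluxes}\label{sec:up}

Differentiation with respect to the flux in the rotation algebra is due to Bellissard \cite{Be}. We need bounds on derivatives of all orders. Let $\ell^1_\sigma$ be the space of functions on $\Z^2$ with finite norm $\|b\|_\sigma=\sum_m|b(m)|e^{\sigma|m|}$. For $\sigma\ge0$ it is a Banach algebra under each product $*_\alpha$.

\begin{Lemma}\label{gevrey}
Let $D$ be a closed disc, and suppose that at flux $\alpha_0$ the operator $T(z,y)$ is invertible for all $z\in D$. Then there are $\sigma,C>0$ and an open interval $I\ni\alpha_0$ with the following property. For $z\in D$ and every $\alpha\in I$, rational or not, $T(z,y)$ is invertible, the coefficients $G_\alpha(m)=g_y(m;z,\alpha)e^{m\cdot y}$ are smooth in $\alpha$, and
$$
\|G_\alpha\|_\sigma\le C,\qquad |\partial_\alpha^kG_\alpha(m)|\le C^{k+1}k!\,k^k\quad(k\ge1).
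$$
\end{Lemma}

\begin{proof}
Let $t$ be the finitely supported sequence of Fourier coefficients of $T(z,y)$. It does not depend on $\alpha$. By \eqref{inv} and compactness of $D$, there is $\sigma>0$ such that $\|G_{\alpha_0}\|_{2\sigma}$ is bounded on $D$.

Put $\mathcal T_\alpha b=t*_\alpha b$. Each $\alpha$-derivative multiplies the term $t(m)b(n-m)$ by $\pi i\,m\wedge(n-m)$, which is $O(|n-m|)$. Since $xe^{-\e x}\le1/\e$, we get
\begin{equation}\label{loss}
\|\mathcal T_\alpha^{(j)}b\|_{\sigma'}\le C(C/\e)^j\|b\|_{\sigma'+j\e},\qquad 0\le\sigma'\le\sigma,\quad\e>0.
\end{equation}
In particular $\|t*_\alpha G_{\alpha_0}-\delta_0\|_\sigma\le C|\alpha-\alpha_0|$. The same bound holds for $G_{\alpha_0}*_\alpha t$. For $\alpha$ near $\alpha_0$, a Neumann series therefore gives an inverse $G_\alpha$ of $t$ in $(\ell^1_\sigma,*_\alpha)$ with $\|G_\alpha\|_\sigma\le C$. Consequently $\mathcal T_\alpha^{-1}$ has norm at most $C$ on each $\ell^1_{\sigma'}$ with $0\le\sigma'\le\sigma$.

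By the resolvent identity and \eqref{loss}, $\mathcal T_\alpha^{-1}$ is smooth in $\alpha$ as an operator from $\ell^1_{\sigma'}$ to $\ell^1_{\sigma''}$ whenever $0\le\sigma''<\sigma'\le\sigma$, and
$$
\partial_\alpha^kG_\alpha=\sum_{r\ge1}\ \sum_{\substack{j_1+\dots+j_r=k\\ j_i\ge1}}\frac{(-1)^rk!}{j_1!\cdots j_r!}\,
\mathcal T_\alpha^{-1}\mathcal T_\alpha^{(j_1)}\mathcal T_\alpha^{-1}\cdots\mathcal T_\alpha^{(j_r)}\mathcal T_\alpha^{-1}\delta_0.
$$
There are $2^{k-1}$ terms. Apply \eqref{loss} with $\e=\sigma/k$ to each of them, starting in $\ell^1_\sigma$ and ending in $\ell^1_0$. Each term has norm at most $k!\,C^{2r+1}(Ck/\sigma)^k$, which proves the lemma.
\end{proof}

\begin{Corollary}\label{flat}
Fix a triple. Suppose that $\alpha_0$ is degenerate and is a limit of other degenerate fluxes. Then there are $c,C>0$ such that, for $\alpha\ne\alpha_0$ near $\alpha_0$,
$$
|X(m;z,\alpha)|\le Ce^{C|m|}\exp\Big(-\frac c{|\alpha-\alpha_0|}\Big),\qquad m\in\Z^2,\ z\in D.
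$$
\end{Corollary}

\begin{proof}
The smooth function $X(m;z,\cdot)$ vanishes on a sequence of distinct points tending to $\alpha_0$. So it vanishes at $\alpha_0$ to infinite order. Taylor's formula and Lemma \ref{gevrey} give
$$
|X(m;z,\alpha)|\le Ce^{C|m|}\big(Ck|\alpha-\alpha_0|\big)^k
$$
for all $k\ge1$. Take $k=\lfloor(eC|\alpha-\alpha_0|)^{-1}\rfloor$.
\end{proof}

\section{Lower bound for the numerator at large energies}\label{sec:low}

\subsection{The Bloch matrix}
Let $p/q$ be a reduced fraction. Let $U_1,U_2$ be the $q\times q$ clock and shift matrices, so that $U_1U_2=e^{2\pi ip/q}U_2U_1$ and $U_1^q=U_2^q=1$. The unitary matrices
$$
\hat w_m=e^{-\pi im_1m_2p/q}U_1^{m_1}U_2^{m_2}
$$
satisfy \eqref{weyl} with $\alpha=p/q$. Moreover $\hat w_{m+qn}=\pm\hat w_m$, and $\Tr\hat w_m=0$ unless $m\in q\Z^2$. The $\hat w_r$ with $r\in\{0,\dots,q-1\}^2$ form an orthonormal basis of the $q\times q$ matrices for the normalized trace. The Bloch matrix is
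$$
\hat T(z,\xi)=\sum_mh(m)e^{m\cdot\xi}\hat w_m-z.
$$
Its inverse has the adjugate $\adj\hat T$ as numerator and $\det\hat T$ as denominator.

Let $\Delta$ be the convex hull of the support of $h$. It is a polygon with $0$ in its interior. Write the endpoints of an edge $\mathfrak e$ of $\Delta$ as $m_{\mathfrak e}$ and $m_{\mathfrak e}+d_{\mathfrak e}n_{\mathfrak e}$, with $n_{\mathfrak e}$ primitive and $d_{\mathfrak e}\ge1$. Put
$$
\ell_{\mathfrak e}=m_{\mathfrak e}\wedge n_{\mathfrak e}\ne0,\qquad
Q_{\mathfrak e}(t)=\sum_{j=0}^{d_{\mathfrak e}}h(m_{\mathfrak e}+jn_{\mathfrak e})t^j.
$$
The polynomial $Q_{\mathfrak e}$ has degree $d_{\mathfrak e}$, and its roots are nonzero.

Fix an irrational $\alpha_0$. Apply Lemma \ref{approx} with $L=\prod_{\mathfrak e}|\ell_{\mathfrak e}|$. For $F$ take the set of $\gamma\in(0,1)$ such that $e^{2\pi i\gamma}$ is a quotient of two roots of some $Q_{\mathfrak e}$. We obtain a sequence of reduced fractions $p/q$, with $q\to\infty$, such that for every edge
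\begin{equation}\label{adm}
|\alpha_0-p/q|\le Cq^{-2},\qquad \gcd(q,\ell_{\mathfrak e})=1,\qquad |\beta-\omega\beta'|\ge cq^{-2}.
\end{equation}
Here $\beta\ne\beta'$ are any two roots of $Q_{\mathfrak e}$ and $\omega$ is any $q$-th root of unity.

In the rest of the paper $p/q$ runs through this sequence, and $q$ is assumed large. The constants $c,C>0$ do not depend on $q$, $z$ or $\xi$. The goal of this section is the following bound.

\begin{Proposition}\label{large}
There are $R_q\to\infty$ with $\ln R_q=o(q)$ such that
$$
\|\adj\hat T(z,\xi)\|\ge1\qquad\text{for all }|z|=R_q\text{ and all }\xi\in\C^2.
$$
\end{Proposition}

\subsection{Products along an edge}
Fix an edge and drop it from the notation. For $t\in\C^*$ let
$$
\varphi_t(\theta)=\ln|Q(te^{2\pi i\theta})|-d\ln\max\{1,|t|\},\qquad \mu_t=\int_\T\varphi_t\,d\theta,\qquad \theta_j=-j\ell p/q.
$$
For $a,b>0$ we have $|ae^{i\phi}-b|\ge(a+b)|\sin(\phi/2)|$. Factoring $Q$, we find points $\vartheta_1,\dots,\vartheta_d\in\T$, depending on $t$, such that
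\begin{equation}\label{phi}
-C+\sum_{i=1}^d\ln\|\theta-\vartheta_i\|_\T\le\varphi_t(\theta)\le C,
\end{equation}
with $C$ independent of $t$. In particular $\mu_t$ is bounded. The functions $e^{\varphi_t}$ are Lipschitz, uniformly in $t$.

\begin{Lemma}\label{birk}
There are $\e_q\to0$ with the following property. For every $t\in\C^*$ there is $j_0\in\Z/q\Z$ such that
$$
\Big|\sum_{j\in J}\big(\varphi_t(\theta_j)-\mu_t\big)\Big|\le\e_qq
$$
for every cyclic interval $J\subset\Z/q\Z$ that does not contain $j_0$.
\end{Lemma}

\begin{proof}
By \eqref{adm}, the $\theta_j$ are $q$ equally spaced points of $\T$. Suppose that two of the points $te^{2\pi i\theta_j}$ were within $q^{-3}$ of roots $\beta$ and $\beta'$ of $Q$, respectively. Then $|\beta-\omega\beta'|\le2q^{-3}$ for a $q$-th root of unity $\omega\ne1$. This contradicts \eqref{adm} if $\beta\ne\beta'$, and it contradicts $|1-\omega|\ge4/q$ if $\beta=\beta'$. So we can choose $j_0$ such that $\varphi_t(\theta_j)\ge-C\ln q$ for all $j\ne j_0$.

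Fix $A>0$, and put $\varphi_t^A=\max\{\varphi_t,-A\}$ and $s=e^{(C-A)/d}$, with $C$ as in \eqref{phi}. Then
$$
0\le\varphi_t^A(\theta)-\varphi_t(\theta)\le\sum_{i=1}^d\ln^+\frac s{\|\theta-\vartheta_i\|_\T}.
$$
Hence $\int(\varphi_t^A-\varphi_t)\le2ds$. At most $2d$ of the points $\theta_j$ are closer than $1/q$ to some $\vartheta_i$. Treating these separately, we get
$$
\sum_{j\ne j_0}(\varphi_t^A-\varphi_t)(\theta_j)\le C\ln q+2d\sum_{k\ge1}\ln^+\frac{sq}k\le C\ln q+2dsq.
$$

For fixed $A$, the functions $\varphi_t^A$ are uniformly bounded and equicontinuous. Let $\e>0$. By unique ergodicity of the rotation by $-\ell\alpha_0$, there is $n$ such that the average of $\varphi_t^A$ over any $n$ consecutive points of an orbit is within $\e$ of $\int\varphi_t^A$, for all $t$. For large $q$ the same holds for the rotation by $-\ell p/q$, with $2\e$ in place of $\e$.

Cut $J$ into blocks of length $n$ and a remainder. The sum in the statement is then at most $(2\e+4ds)q+C\ln q+C(A,n)$ in absolute value, uniformly in $t$ and $J$. Since $\e$ and $s$ can be taken arbitrarily small, the lemma follows.
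\end{proof}

\subsection{Proof of Proposition \ref{large}}
The norm of the adjugate of a $q\times q$ matrix is the product of its $q-1$ largest singular values. By the min-max principle it suffices to find a hyperplane of $\C^q$ on which $\|\hat T\psi\|\ge\|\psi\|$.

Let $y=\Re\xi$, $K=\sum_m|h(m)|$ and $W=\max_{m\in\Delta}e^{m\cdot y}\ge1$. There is $\kappa\in(0,1)$, depending only on $\Delta$, such that for every $y$ some edge $\mathfrak e$ satisfies
\begin{equation}\label{edge}
e^{m\cdot y}\le W^{1-\kappa}\quad\text{for all }m\in(\Delta\cap\Z^2)\setminus\mathfrak e,
\qquad \max_{m\in\mathfrak e}e^{m\cdot y}=W.
\end{equation}
Indeed, for a unit vector $y$ the maximum of $m\cdot y$ over $\Delta$ is positive, and all maximizers lie on one edge. That edge and some $\kappa$ work for all nearby directions. The claim follows by compactness and homogeneity.

Choose $\e_q\ge0$ so that Lemma \ref{birk} holds for all edges, and set
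$$
R_q=\big(q^2e^{\e_qq}\big)^{1/\kappa}.
$$
Let $|z|=R_q$. If $2KW\le R_q$, then all singular values of $\hat T$ are at least $R_q/2$, and we are done. So assume $W>R_q/2K$. Take the edge in \eqref{edge} and drop it from the notation. Its contribution to $\hat T$ is
$$
B=\sum_{j=0}^dh(m+jn)e^{(m+jn)\cdot\xi}\hat w_{m+jn}=e^{m\cdot\xi}\,\hat w_m\,Q\big(e^{n\cdot\xi-\pi i\ell p/q}\hat w_n\big),
$$
and $\|\hat T-(B-z)\|\le KW^{1-\kappa}$.

Let $e_0$ be a unit eigenvector of $\hat w_n$, and put $e_j=\hat w_m^je_0$. By \eqref{weyl}, $e_j$ is an eigenvector of $\hat w_n$ whose eigenvalue is $e^{2\pi i\theta_j}$ times that of $e_0$. So any $q$ consecutive vectors $e_j$ form an orthonormal basis, and
$$
Be_j=a_je_{j+1},\qquad |a_j|=We^{\varphi_t(\theta_j)},
$$
for some $t$ with $|t|=e^{n\cdot y}$. Shift the indices so that $j_0=q-1$ in Lemma \ref{birk}. With $W'=We^{\mu_t}\ge cW$, we then have
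\begin{equation}\label{prod}
e^{-\e_qq}\le\frac{|a_j\cdots a_k|}{(W')^{k-j+1}}\le e^{\e_qq},\qquad 0\le j\le k\le q-2.
\end{equation}

In the basis $e_0,\dots,e_{q-1}$, the vector $f=(B-z)\psi$ satisfies $f_{j+1}=a_j\psi_j-z\psi_{j+1}$ for $0\le j\le q-2$. We distinguish two cases.

Case I: $W'\le R_q$. On the hyperplane $\psi_0=0$ we solve forward:
$$
\psi_k=-\sum_{j=1}^k\frac{a_j\cdots a_{k-1}}{z^{k-j+1}}f_j.
$$

Case II: $W'>R_q$. On the hyperplane $\psi_{q-1}=0$ we solve backward:
$$
\psi_j=\sum_{k=j}^{q-2}\frac{z^{k-j}}{a_j\cdots a_k}f_{k+1}.
$$

In both cases \eqref{prod} bounds every coefficient by $e^{\e_qq}/W'$. So $\|\psi\|\le qe^{\e_qq}\|f\|/W'$ on the chosen hyperplane. Since $W^\kappa\ge cq^2e^{\e_qq}$, we conclude that on this hyperplane
$$
\|\hat T\psi\|\ge W^{1-\kappa}\big(cW^\kappa q^{-1}e^{-\e_qq}-K\big)\|\psi\|\ge\|\psi\|
$$
for large $q$.\qed

\section{A B\'ezout identity for the numerators}\label{sec:bez}

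Put $x=(e^{q\xi_1},e^{q\xi_2})\in(\C^*)^2$, and write $x^n=x_1^{n_1}x_2^{n_2}$. Conjugation by $\hat w_l$ multiplies $\hat w_m$ by $e^{2\pi i(l\wedge m)p/q}$. Since $\gcd(p,q)=1$, every translation of $\xi$ by an element of $(2\pi i/q)\Z^2$ is realized by such a conjugation. It follows that
\begin{equation}\label{Pf}
\det\hat T(z,\xi)=P(x,z),\qquad \adj\hat T(z,\xi)=\sum_{r\in\{0,\dots,q-1\}^2}f_r(x,z)\,e^{r\cdot\xi}\,\hat w_r,
\end{equation}
where $P$ and the $f_r$ are Laurent polynomials in $x$, and polynomials of degree at most $q$ in $z$. Their exponents in $x$ lie in $\Delta$ and in $\Delta-[0,1]^2$, respectively. These sets do not depend on $q$.

Let $\rho(x)=\prod_{j=1}^2\max\{|x_j|,|x_j|^{-1}\}$ and $|f|=(\sum_r|f_r|^2)^{1/2}$. Since $\|\hat T\|\le(K+|z|)W$ and $W^q\le\rho(x)^C$, we have
\begin{equation}\label{size}
|P(x,z)|+|f(x,z)|\le(C+C|z|)^q\rho(x)^C.
\end{equation}

\begin{Proposition}\label{bezout}
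Let $D$ be a closed disc of positive radius. There is a finite set $\mathcal E\subset\Z^2$, independent of $q$, and there are $z_q\in D$ and $\gamma_{r,n}\in\C$, such that
$$
1=\sum_r\sum_{n\in\mathcal E}\gamma_{r,n}\,x^nf_r(x,z_q),\qquad \sum_{r,n}|\gamma_{r,n}|\le e^{o(q^2)}.
$$
\end{Proposition}

We first obtain the identity at large energies from Skoda's division theorem, which Brownawell \cite{Bw} used in the same way for the effective Nullstellensatz. We then move it to $D$ by Cramer's rule.

\begin{Theorem}[Skoda {\cite[Th\'eor\`eme 1]{Sk}}]\label{skoda}
Let $\Omega\subset\C^2$ be open and pseudoconvex, and let $\phi$ be plurisubharmonic on $\Omega$. Let $f=(f_1,\dots,f_k)$, $k\ge3$, be holomorphic on $\Omega$, with $\int_\Omega|f|^{-10}e^{-\phi}<\infty$. Then there is a holomorphic $\gamma=(\gamma_1,\dots,\gamma_k)$ with $\sum_j\gamma_jf_j=1$ and
$$
\int_\Omega|\gamma|^2|f|^{-8}e^{-\phi}\le2\int_\Omega|f|^{-10}e^{-\phi}.
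$$
\end{Theorem}

This is Skoda's theorem in dimension two, with his exponent equal to $2$. The constant does not depend on $k$.

\begin{Lemma}\label{cramer}
Let $a_1(z),\dots,a_k(z)$ be $\C^n$-valued polynomials of degree at most $q$, and let $0\ne b\in\C^n$. Suppose that for every $z$ with $|z|=R$ we can write $b=\sum_j\gamma_ja_j(z)$ with $\sum_j|\gamma_j|\le\Lambda$. Let $D\subset\{|z|<R\}$ be a closed disc of radius $r_0>0$. Then for some $z_0\in D$ we can write
$$
b=\sum_j\gamma'_ja_j(z_0),\qquad \sum_j|\gamma_j'|\le n\Lambda(2R/r_0)^{nq}.
$$
\end{Lemma}

\begin{proof}
Let $s\le n$ be the maximal rank of the matrix with columns $a_j(z)$. Choose an $s\times s$ minor $\mathfrak m$ and a point $z_0\in D$ that maximize $|\mathfrak m(z_0)|$ among all such minors and points. Let $J$ be the set of columns of $\mathfrak m$. For $j\in J$, let $\mathfrak m_j$ be the same minor with the column $a_j$ replaced by $b$.

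At a point of the circle $|z|=R$ where $\mathfrak m\ne0$, the columns in $J$ span all the others, hence also $b$. By Cramer's rule,
$$
\mathfrak m(z)\,b=\sum_{j\in J}\mathfrak m_j(z)a_j(z).
$$
Both sides are polynomials, so this holds for all $z$.

Every $s\times s$ minor has degree at most $nq$ and is bounded by $|\mathfrak m(z_0)|$ on $D$. By Bernstein's inequality it is bounded by $|\mathfrak m(z_0)|(2R/r_0)^{nq}$ on the circle. Expanding $b$ in the columns $a_i(z)$ shows that $|\mathfrak m_j|\le\Lambda|\mathfrak m(z_0)|(2R/r_0)^{nq}$ on the circle. By the maximum principle the same bound holds at $z_0$. Take $\gamma_j'=\mathfrak m_j(z_0)/\mathfrak m(z_0)$ for $j\in J$, and $\gamma_j'=0$ otherwise.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bezout}]
Let $|z|=R_q$. Since $|e^{r\cdot\xi}|\le\rho(x)$, Proposition \ref{large} and \eqref{Pf} give
$$
1\le\rho(x)\sum_r|f_r(x,z)|\le q\rho(x)|f(x,z)|,\qquad x\in(\C^*)^2.
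$$
Apply Theorem \ref{skoda} on $\Omega=(\C^*)^2$ with $\phi=14\ln\rho$. We have $\int|f|^{-10}e^{-\phi}\le q^{10}\int\rho^{-4}\le Cq^{10}$. Using \eqref{size}, we obtain holomorphic functions $\gamma_r$ with $\sum_r\gamma_rf_r=1$ and
$$
\sum_r\int_\Omega|\gamma_r|^2\rho^{-C_1}\le R_q^{Cq},
$$
where $C_1$ does not depend on $q$.

The monomials $x^n$ are orthogonal on each torus $|x_j|=\mathrm{const}$. The integral $\int|x^n|^2\rho^{-C_1}$ is finite only for $n$ in a finite set $\mathcal E$. So $\gamma_r=\sum_{n\in\mathcal E}\gamma_{r,n}x^n$, with $\sum_{r,n}|\gamma_{r,n}|\le R_q^{Cq}$.

The constant $1$ and the Laurent polynomials $x^nf_r(\cdot,z)$, $n\in\mathcal E$, lie in a space whose dimension does not depend on $q$. Lemma \ref{cramer} gives the identity at some $z_q\in D$, with the sum of the absolute values of the coefficients at most $R_q^{Cq}$. This is $e^{o(q^2)}$, because $\ln R_q=o(q)$.
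\end{proof}

\section{Zero measure spectrum}\label{sec:end}

\subsection{Degenerate fluxes are isolated}

\begin{Theorem}\label{isolated}
For every triple, no degenerate flux is a limit of other degenerate fluxes.
\end{Theorem}

Suppose that $\alpha_0$ is such a limit for the triple $(D,y^1,y^2)$, and take the fractions $p/q$ from \eqref{adm}. Let $\mathcal Y=\{\pm y^1,\pm y^2\}$. For $y\in\mathcal Y$ let $v(y)$ be the slope of $N(z,\cdot)$ at $y$, at flux $\alpha_0$. These four slopes are distinct, by Definition \ref{deg}(2). Let $\mathbb T_y$ be the torus $\{|x_j|=e^{qy_j},\ j=1,2\}$, and let $\langle\cdot\rangle_y$ denote the average over it.

The matrices $\hat w_m$ satisfy \eqref{weyl}. So Lemma \ref{gevrey} gives, for $z\in D$ and $\Re\xi=y\in\mathcal Y$, the absolutely convergent expansion
\begin{equation}\label{blochinv}
\hat T(z,\xi)^{-1}=\sum_mg_y(m;z,p/q)\,e^{m\cdot\xi}\,\hat w_m.
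\end{equation}
In particular $P(\cdot,z)$ has no zeros on $\mathbb T_y$. Write $P(x,z)=\sum_nP_n(z)x^n$. We show that one monomial dominates on each of the four tori. In the language of amoebas \cite{FPT}, $v(y)$ is the order of the component of the complement that contains $qy$.

\begin{Lemma}\label{dominant}
Let $y\in\mathcal Y$ and $v=v(y)$. Then $v\in\Z^2$. Uniformly for $z\in D$ and $x\in\mathbb T_y$, as $q\to\infty$,
$$
\frac{P_n(z)x^n}{P(x,z)}\longrightarrow\begin{cases}1,&n=v,\\0,&n\ne v.\end{cases}
$$
\end{Lemma}

\begin{proof}
We have $x_j\partial_{x_j}P/P=q^{-1}\Tr(\hat T^{-1}\partial_{\xi_j}\hat T)$. Insert \eqref{blochinv}. The product is a series in the $e^{im\cdot\Im\xi}\hat w_m$, whose coefficient sequence is bounded in $\ell^1_\sigma$ by Lemma \ref{gevrey}. Only the terms with $m\in q\Z^2$ contribute to the trace. Therefore, on $\mathbb T_y$,
$$
\frac{x_j\partial_{x_j}P}P=\sum_mg_y(-m;z,p/q)h(m)m_j+O(e^{-\sigma q}),
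$$
and the error term has average zero. So the sum on the right is the winding number of $P$ in the variable $x_j$, which is an integer. By Lemma \ref{gevrey} it converges, uniformly in $z$, to the same sum at flux $\alpha_0$. The real part of that limit is $v_j$, by \eqref{v}. Hence $v_j$ is an integer, and the sum equals $v_j$ for large $q$.

It follows that the logarithmic derivatives of $x^{-v}P$ along $\mathbb T_y$ are $O(e^{-\sigma q})$. Thus $x^{-v}P$ equals a nonzero constant times $1+o(1)$ on $\mathbb T_y$. Taking Fourier coefficients gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isolated}]
Let $z=z_q\in D$ be the energy given by Proposition \ref{bezout}. For a Laurent polynomial $F(x)$ put
$$
\Phi(F)=\langle F/P\rangle_{y^1}+\langle F/P\rangle_{-y^1}-\langle F/P\rangle_{y^2}-\langle F/P\rangle_{-y^2}.
$$
We estimate $\Phi(x^v)$, where $v=v(y^1)$, in two ways.

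The four slopes are distinct, so Lemma \ref{dominant} gives $\Phi(P_v(z)x^v)=1+o(1)$. By \eqref{size} on the unit torus, $|P_v(z)|\le e^{Cq}$. Hence
\begin{equation}\label{lower}
|\Phi(x^v)|\ge e^{-Cq}.
\end{equation}

Next, compare \eqref{Pf} with \eqref{blochinv}. On $\mathbb T_y$ we get
$$
\frac{f_r(x,z)}{P(x,z)}=\sum_{n\in\Z^2}\pm\,g_y(r+qn;z,p/q)\,x^n.
$$
The signs come from $\hat w_{r+qn}=\pm\hat w_r$ and do not depend on $y$. By \eqref{X}, this means that $\Phi(x^nf_r)=\pm X(r-qn;z,p/q)$. For $n$ in the fixed finite set $\mathcal E+v$ we have $|r-qn|\le Cq$. Since $|\alpha_0-p/q|\le Cq^{-2}$, Corollary \ref{flat} gives
$$
|\Phi(x^nf_r)|\le e^{Cq-cq^2},\qquad n\in\mathcal E+v.
$$
Multiply the identity of Proposition \ref{bezout} by $x^v$ and apply $\Phi$. We obtain
$$
|\Phi(x^v)|\le e^{o(q^2)-cq^2},
$$
which contradicts \eqref{lower} for large $q$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
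By Theorem \ref{isolated}, the degenerate fluxes of a given triple form a subset of $\R$ all of whose points are isolated. Such a set is countable. There are countably many triples, so only countably many irrational fluxes are degenerate for some triple. For every other irrational flux, the critical energies form a null set by Proposition \ref{todeg}.\qed

\subsection{Proof of Theorem \ref{main}}
Let $h\circ M=h$, where $M$ has order $3$, $4$ or $6$. The matrix $M$ has no real eigenvector. So the support of $h$ spans $\R^2$, and Theorem \ref{main2} applies.

Let $\alpha$ be irrational. The automorphism $w_m\mapsto w_{Mm}$ maps $T(E,M^Ty)$ to $T(E,y)$. Therefore $N(E,M^Ty)=N(E,y)$, and $\Gamma(E)$ is invariant under $M$. If $E\in\Sigma_\alpha$, then by Proposition \ref{trop} the function $N(E,\cdot)$ is not affine near $0$. So $\Gamma(E)$ contains some $v\ne0$. It then contains $\pm v$ and $\pm Mv$, and has nonempty interior. Thus every point of $\Sigma_\alpha$ is critical, and $\Sigma_\alpha$ has zero measure for all but countably many $\alpha$.

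By Proposition \ref{trop} and \eqref{thouless}, $\int\ln|E-t|\,d\nu(t)>-\infty$ for every $E$. So $\nu$ has no atoms. Since $\tau$ is faithful, $H_\alpha$ has no eigenvalues, and in particular $\Sigma_\alpha$ has no isolated points. When $\Sigma_\alpha$ has zero measure, it is therefore a Cantor set, and the spectrum of $H_\alpha$ is purely singular continuous.\qed

\subsection{Proof of Corollary \ref{selfdual}}
Let $h(k,0)=h(0,k)=V_k$ for $k\ne0$, let $h(0,0)=2V_0$, and let $h=0$ elsewhere. Since $V$ is even, $h$ is invariant under the rotation by $\pi/2$.

On $\ell^2(\Z)$, the shift $(u_n)\mapsto(u_{n+1})$ and multiplication by $e^{2\pi i(\theta+n\alpha)}$ satisfy the same commutation relation as $w_{(1,0)}$ and $w_{(0,1)}$. For irrational $\alpha$ the rotation algebra is simple. So the two pairs generate isomorphic $C^*$-algebras, by an isomorphism that maps $H_\alpha$ to $L$. Hence the spectrum of $L$ is $\Sigma_\alpha$ for every $\theta$, and Theorem \ref{main} applies.\qed

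\end{document}
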